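\documentclass[a4paper, 11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathtools, bm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\comm}{\operatorname{comm}}
\newcommand{\mean}{\operatorname{mean}}
\newcommand{\Aut}{\mathcal{A}}
\newcommand{\Int}{\mathcal{M}}
\newcommand{\Eis}{\mathcal{E}}
\newcommand{\Tw}{\mathcal{X}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bu}{\mathbf{u}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
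\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{definition-proposition}[proposition]{Definition--Proposition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\title{Multiplicity one and the discrete spectrum \\ for BD-covers of general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
	The general linear factors of Levi subgroups in Brylinski--Deligne covers of symplectic and orthogonal groups carry the Savin covers. For these covers and for the Kazhdan--Patterson covers, in every rank and degree over a number field, we prove multiplicity one and strong multiplicity one for the genuine discrete spectrum. We also show that cuspidal supports are determined by Satake parameters, and that the residual spectrum consists of generalized Speh representations. These are the analogues of theorems of Shalika, Piatetski-Shapiro, Jacquet--Shalika and M\oe glin--Waldspurger. The proofs use neither Whittaker models nor the trace formula.
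\end{abstract}

{\scriptsize
	\begin{tabular}{ll}
		\textbf{MSC (2020)} & Primary 11F70; Secondary 11F72, 22E55 \\
		\textbf{Keywords} & BD-cover, multiplicity one, residual spectrum
	\end{tabular}}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
\subsection{Motivation}
Consider a symplectic or special orthogonal group $G$ and an $m$-fold cover $\tilde{G}$ in the sense of Brylinski--Deligne \cite{BD01}, called a BD-cover. Prompted by the work of Heiermann and Wu \cite{HW25}, Li \cite{Li25} proved that the Levi subgroups of $\tilde{G}$ are decomposed, unless $G$ is the split $\SO(4)$. This means that the preimages of the factors of a Levi subgroup $\prod_i \GL_{d_i} \times G^\flat$ commute with each other. Parabolic induction and Eisenstein series on $\tilde{G}$ are thus built from smaller classical groups and from certain covers of general linear groups, the Savin covers.

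For linear groups, such a reduction is effective because the automorphic spectrum of $\GL_k$ is governed by three theorems.
\begin{itemize}
	\item A cuspidal representation occurs with multiplicity one, and it is determined by almost all of its local components (Shalika \cite{Sh74}, Piatetski-Shapiro \cite{PS79}).
	\item The cuspidal support of an automorphic representation is determined by almost all of its Satake parameters (Jacquet--Shalika \cite{JS81}).
	\item The residual spectrum consists of the generalized Speh representations (M\oe glin--Waldspurger \cite{MW89}).
\end{itemize}
Their proofs rest on the uniqueness of Whittaker models, which fails for covers \cite{KP84}.

\textbf{Question}. Do these three theorems hold for covers of $\GL_k$?

The answers known to us come from comparisons of trace formulas for the Kazhdan--Patterson covers. Flicker \cite{Fl80} treated $k = 2$. Flicker and Kazhdan \cite{FK86} obtained multiplicity one and rigidity for cuspidal representations under local conditions, which include the presence of a supercuspidal component. Mezo \cite{Me01} compared the full trace formulas under restrictions relating $m$ and $k$. As for the residual spectrum, even the existence of generalized Speh representations has been conjectural. They were studied by Suzuki \cite{Su98}, and they are the input of Kaplan's doubling integrals for covers of symplectic groups \cite{Ka19}; see \cite{Liu26} for the recent status of their construction.

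In this article we answer the question affirmatively for all $k$ and $m$, with no local conditions.

\subsection{Main results and strategy}
Let $F$ be a number field containing the $m$-th roots of unity. A BD-cover of $\GL_k$ over $F$ is determined by a quadratic form
\begin{equation}\label{eqn:Q}
	Q_k = \alpha \sum_{i=1}^k \mathsf{X}_i^2 + \beta \sum_{1 \leq i < j \leq k} \mathsf{X}_i \mathsf{X}_j, \quad \alpha, \beta \in \Z.
\end{equation}
We assume throughout that
\begin{equation}\label{eqn:hyp}
	\gcd(m, 2\alpha - \beta) \;\text{divides}\; \beta, \quad \text{and we put} \quad r := m / \gcd(m, 2\alpha - \beta).
\end{equation}
This holds for all Savin covers ($\beta = 0$) and for all Kazhdan--Patterson covers ($2\alpha - \beta = \pm 1$). Write $\pi[x] := \pi \otimes |\det|^{x/r}$. By a \emph{twist} of $\pi$ we mean $\pi \otimes (\chi \circ \det)$, where $\chi$ is a Hecke character with $\chi^r = 1$. All representations are genuine, and square-integrable ones are normalized to be trivial on the positive real scalars. We prove the following.
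\begin{itemize}
	\item \emph{Multiplicity one and strong multiplicity one}. If two irreducible subspaces of the discrete spectrum have isomorphic components at almost all places, then they are equal (Corollary \ref{prop:mult-one}). The cuspidal case is Theorem \ref{prop:cuspidal}.
	\item \emph{Rankin--Selberg $L$-functions}. Every cuspidal $\tau$ has an invariant $\sigma(\tau) > 0$ with the following property. The partial $L$-function $L^S(s, \tau \times \tau'^\vee)$ is holomorphic and nonzero for $\Re s \geq (\sigma(\tau) + \sigma(\tau'))/2$, except for a simple pole at $s = \sigma(\tau)$ when $\tau'$ is a twist of $\tau$ (Theorem \ref{prop:L}).
	\item \emph{Cuspidal supports}. The Satake parameters of $\tau_1[x_1] \times \cdots \times \tau_N[x_N]$ at almost all places determine the pairs $(\tau_i, x_i)$, up to order and twists (Theorem \ref{prop:JS}). In particular, no cuspidal representation is nearly equivalent to a constituent of an Eisenstein series.
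	\item \emph{The residual spectrum}. For every cuspidal $\tau$ and every $N \geq 1$, the Eisenstein series induced from
	\[ \tau\left[\tfrac{N-1}{2} \sigma(\tau)\right] \times \tau\left[\tfrac{N-3}{2} \sigma(\tau)\right] \times \cdots \times \tau\left[\tfrac{1-N}{2} \sigma(\tau)\right] \]
	has a nonzero square-integrable multi-residue, and these residues exhaust the discrete spectrum (Theorem \ref{prop:MW}). The space of residues is irreducible for Savin covers. In general it is the direct sum of the distinct twists of one irreducible representation (Theorem \ref{prop:Speh-minimal}).
\end{itemize}
We do not determine the number $\sigma(\tau)$; see Remark \ref{rem:sigma}.

Here is the argument for cuspidal multiplicity one on a Savin cover. Let $\tau_1$ and $\tau_2$ be orthogonal spaces of cusp forms with the same Satake parameters. Since $\GL_k \times \GL_k \subset \GL_{2k}$ is decomposed, we may induce $\tau_1 \boxtimes \tau_2$. The global intertwining operator involves $L^S(s, \tau_1 \times \tau_2^\vee)$, whose logarithm has non-negative coefficients. Landau's lemma then forces the operator to have a pole at some $s > 0$. By the general theory of Eisenstein series, the residue is positive semi-definite. But it sends the space induced from $\tau_1 \boxtimes \tau_2$ to the space induced from $\tau_2 \boxtimes \tau_1$, and these are orthogonal. So the residue vanishes there, a contradiction.

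The same pole allows us to append a cuspidal factor to any square-integrable form whose cuspidal support has a suitable shape. Conversely, an extremal exponent cuts any residual form into two square-integrable pieces. These two operations, together with the Hermitian symmetry of unitary representations, determine the residual spectrum. No classification of local representations is needed.

Several ingredients are classical. The continuation of Euler products through constant terms is due to Langlands \cite{La71}, and to Gao \cite{Ga18} for BD-covers. Our use of Landau's lemma, and the passage from $L$-functions to cuspidal supports, follow the pattern of \cite{JS81}. Positivity of residual intertwining operators was exploited for another purpose by Lapid and Rallis \cite{LR03}. The multi-residues are modelled on Jacquet's \cite{Ja84}. Arguments with extremal exponents are familiar from the Langlands classification and from the work of M\oe glin \cite{Mo01}. For Levi subgroups that are not decomposed, we use a variant of the metaplectic tensor products of Mezo and Takeda \cite{Me04, Ta16}.

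\subsection{Layout}
The covers and their Satake parameters are set up in \S\ref{sec:BD}, and tensor products in \S\ref{sec:tensor}. The pole is produced in \S\ref{sec:Euler} and applied to cusp forms in \S\ref{sec:cuspidal}. Cuspidal supports and $L$-functions are the subject of \S\ref{sec:support}, and the residual spectrum that of \S\ref{sec:residual}. We return to classical groups in \S\ref{sec:classical}.

\subsection{AI use declaration}
This article was written by a large language model.

\subsection{Notation and conventions}
We write $\A$ for the ad\`ele ring of $F$. At a finite place $v$ we have the ring of integers $\mathfrak{o}_v$, a uniformizer $\varpi_v$ and the residual cardinality $q_v$. We fix an embedding $\mu_m(F) \hookrightarrow \CC^\times$, and ``genuine'' refers to it.

The global Hilbert symbol of degree $r$ is $(\cdot, \cdot): \A^\times \times \A^\times \to \CC^\times$. Let $\Tw$ be the group of Hecke characters $\chi$ with $\chi^r = 1$. By class field theory, $\xi \mapsto (\xi, \cdot)$ is an isomorphism $F^\times / F^{\times r} \to \Tw$. Since $F^\times$ is the product of a free abelian group with a cyclic group of order divisible by $r$, the $\Z/r\Z$-module $\Tw$ is free.

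Put $G_k := \GL_k$. Parabolic and Levi subgroups are standard, and $K$ is the standard maximal compact subgroup of $G_k(\A)$. A tilde denotes the preimage in the ad\`elic cover. Automorphic forms are genuine and $\tilde{K}$-finite, and subrepresentations are understood in the corresponding sense. Our reference for the general theory is \cite{MW95}, which is written for covering groups.

\section{BD-covers of general linear groups}\label{sec:BD}
Fix $\alpha$ and $\beta$ satisfying \eqref{eqn:hyp}. For each $k$ there is a central $\mathbf{K}_2$-extension of $G_k$ with quadratic form \eqref{eqn:Q}; see \cite[\S 2.6]{GG18}. It is unique up to isomorphism: by \cite[Theorem 7.2]{BD01} two of them differ by an extension of $\Z$ by $\mathbb{G}_{\mathrm{m}}$, and such an extension splits by Hilbert 90. We may therefore choose them so that each restricts to the previous one in the upper left corner.

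We obtain $m$-fold covers $\tilde{G}_1 \subset \tilde{G}_2 \subset \cdots$ of the groups $G_k(\A)$. They split canonically over $G_k(F)$ and over unipotent radicals. The positive real scalars, embedded diagonally at the Archimedean places, lift uniquely to a subgroup $A_k \subset \tilde{G}_k$. Likewise we have $A_M \subset \tilde{M}$ for every Levi subgroup $M$. Put
\[ a := (2\alpha - \beta) r/m, \quad b := \beta r/m. \]
These are integers by \eqref{eqn:hyp}, and $\gcd(a, r) = 1$. For commuting $g, g' \in G_k(\A)$, let $\comm(g, g')$ be the commutator of their lifts.

\begin{lemma}\label{prop:comm}
	If $g$ and $g'$ lie in different blocks of a Levi subgroup, then $\comm(g, g') = (\det g, \det g')^b$. If $z \in \A^\times$ is a scalar and $g \in G_k(\A)$, then $\comm(z, g) = (z, \det g)^{a + kb}$.
\end{lemma}
\begin{proof}
	Both sides are continuous and bimultiplicative, and special linear groups over local fields are perfect. Hence we may take diagonal matrices and apply \cite[Corollary 3.14]{BD01}. The bilinear form of $Q_k$ takes the value $\beta$ on $(e_i, e_j)$ for $i \neq j$, and the value $2\alpha + (k-1)\beta$ on $(e_1 + \cdots + e_k, e_1)$.
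\end{proof}

In particular $A_M$ is central in $\tilde{M}$. Given $M = G_{k_1} \times \cdots \times G_{k_N} \subset G_k$, let $\iota_i: \tilde{G}_{k_i} \to \tilde{M}$ be the embedding in the upper left corner, followed by conjugation by a permutation matrix in $G_k(F)$ that moves this corner, in order, to the $i$-th block. By Lemma \ref{prop:comm}, another such matrix changes $\iota_i(g)$ by a factor $(\pm 1, \det g)^b$. This will be immaterial.

We turn to Satake parameters. For almost all $v$, the local cover $\tilde{G}_{k, v}$ has degree prime to $q_v$ and comes with a splitting over $G_k(\mathfrak{o}_v)$. Choose a lift $\tilde{e}_1 \in \tilde{G}_{1, v}$ of $\varpi_v^r$. Since $m$ divides $2\alpha r$ and $\beta r$, it commutes with the preimage of $G_1 \times G_{k-1}$. Its conjugates under monomial matrices are therefore $k$ central elements $\tilde{e}_1, \ldots, \tilde{e}_k$ of the covering torus $\tilde{T}_v$.

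Let $w_{ij}(x)$ and $h_{ij}(x) = w_{ij}(x) w_{ij}(1)^{-1}$ be Steinberg's elements, formed from the canonical lifts of the root subgroups. We have $\tilde{e}_i w_{ij}(1) \tilde{e}_i^{-1} = w_{ij}(\varpi_v^r)$, and so
\begin{equation}\label{eqn:h}
	h_{ij}(\varpi_v^r) = \tilde{e}_i \tilde{e}_j^{-1}.
\end{equation}

An irreducible unramified representation $\pi_v$ of $\tilde{G}_{k,v}$ corresponds to a Weyl orbit of unramified genuine characters $\omega$ of the center of $\tilde{T}_v$; see \cite{Li12, GG18}. Define the multiset
\[ t_v(\pi_v) := \{ \omega(\tilde{e}_1), \ldots, \omega(\tilde{e}_k) \}, \]
and write $\Tr t_v^j$ for its $j$-th power sum. We have $t_v(\pi_v[x]) = q_v^{-x} t_v(\pi_v)$. If $\pi_v$ is unitary, then it is its own Hermitian dual, so
\begin{equation}\label{eqn:Hermitian}
	\overline{t_v}^{\,-1} = t_v.
\end{equation}
In that case the entries of $t_v$ are also bounded by a power of $q_v$ with exponent independent of $v$. For a Levi subgroup we obtain one multiset for each block.

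\begin{definition}
	A \emph{class} of rank $k$ is a family $c = (t_v)_v$ of multisets of $k$ nonzero complex numbers, taken up to changes at finitely many places. We write $c[x] := (q_v^{-x} t_v)_v$, and $c \boxplus c'$ for the place-wise union.
\end{definition}

Let $\Aut^2_k$ be the space of square-integrable automorphic forms on $G_k(F) A_k \backslash \tilde{G}_k$, and $\Aut^0_k$ the subspace of cusp forms. Both are direct sums of irreducible representations. Define $\Aut^2_M$ and $\Aut^0_M$ likewise. Let $\Aut^2(c) \subset \Aut^2_k$ be the sum of the irreducible subrepresentations of class $c$, and put $\Aut^0(c) := \Aut^2(c) \cap \Aut^0_k$. We call $c$ \emph{discrete} (resp.\ \emph{cuspidal}) if $\Aut^2(c) \neq 0$ (resp.\ $\Aut^0(c) \neq 0$).

\section{Twists and tensor products}\label{sec:tensor}
A character $\chi \in \Tw$ acts unitarily on $\Aut^2_k$, through multiplication by $\chi \circ \det$.

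\begin{definition}
	A subrepresentation $V \subset \Aut^2_k$ is \emph{stable} if $\chi V = V$ for all $\chi \in \Tw$. It is \emph{minimal} if it is stable and nonzero, and has no other nonzero stable subrepresentation.
\end{definition}

The spaces $\Aut^2(c)$ and $\Aut^0(c)$ are stable, because $\chi_v(\varpi_v^r) = 1$. A nonzero stable subrepresentation which is not minimal is the orthogonal sum of two nonzero stable ones.

\begin{proposition}\label{prop:Clifford}
	Let $V \subset \Aut^2_k$ be minimal, let $\pi \subset V$ be irreducible, and put $d := \gcd(r, a + kb)$. Then
	\[ V = \bigoplus_{\chi \in \Tw / \Tw^d} \chi\pi, \]
	and any two summands are non-isomorphic at infinitely many places. If $\beta = 0$, then $V$ is irreducible.
\end{proposition}
\begin{proof}
	By minimality $V = \sum_\chi \chi\pi$. By Lemma \ref{prop:comm}, right translation by a scalar $\xi \in F^\times$ multiplies automorphic forms by $(\xi, \det(\cdot))^{-a-kb}$. It preserves $\pi$, so the subspace $\chi\pi$ depends only on $\chi$ modulo $\Tw^{a+kb} = \Tw^d$.

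	Suppose $\chi\pi$ and $\pi$ are isomorphic at almost all places. The lifts of the scalars $z^{r/d}$ are central, so a comparison of central characters gives $\chi^{kr/d} = 1$. Now $\gcd(d, k) = 1$ because $\gcd(a, r) = 1$. Hence $\chi^{r/d} = 1$, and $\chi \in \Tw^d$ since $\Tw$ is free over $\Z/r\Z$. Finally, $\beta = 0$ implies $d = 1$.
\end{proof}

Let $M = G_{k_1} \times \cdots \times G_{k_N}$ and let $\phi$ be an automorphic form on $\tilde{M}$. An \emph{$i$-th slice} of $\phi$ is a function $g \mapsto \phi(\iota_i(g) y)$, where $y \in \tilde{M}$ has $i$-th block equal to $1$. It is an automorphic form on $\tilde{G}_{k_i}$. When $y$ varies in a compact set, these slices stay in a finite-dimensional space.

\begin{definition}
	For stable $V_i \subset \Aut^2_{k_i}$, let $V_1 \boxtimes \cdots \boxtimes V_N$ be the subrepresentation of $\Aut^2_M$ formed by those $\phi$ whose $i$-th slices all lie in $V_i$, for every $i$.
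\end{definition}

When $\beta = 0$ this is the ordinary tensor product.

\begin{proposition}\label{prop:tensor}
	Let $V_i, V'_i \subset \Aut^2_{k_i}$ be stable.
	\begin{enumerate}
		\item If every $V_i$ is nonzero, so is $V_1 \boxtimes \cdots \boxtimes V_N$.
		\item If $V_i \perp V'_i$ for some $i$, then $V_1 \boxtimes \cdots \boxtimes V_N$ is orthogonal to $V'_1 \boxtimes \cdots \boxtimes V'_N$.
		\item Conjugation by a block permutation matrix permutes the factors $V_i$.
		\item The sum of the irreducible subrepresentations of $\Aut^2_M$ with classes $(c_1, \ldots, c_N)$ is $\Aut^2(c_1) \boxtimes \cdots \boxtimes \Aut^2(c_N)$. The same holds for cusp forms.
	\end{enumerate}
\end{proposition}
\begin{proof}
	For (i), consider the open subgroup $U := \A^{\times r} \prod_{v \nmid m\infty} \mathfrak{o}_v^\times$ of $\A^\times$. The Hilbert symbol is trivial on $U \times U$ and on $F^\times \times F^\times$. So we may define
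	\[ \vartheta(x, \xi u) := (\xi, x)^{-b} \quad (x \in F^\times U, \; \xi \in F^\times, \; u \in U), \]
	and extend $\vartheta$ by zero to $\A^\times \times \A^\times$. For $\xi \in F^\times$ and $u \in U$ it satisfies
	\begin{gather*}
		\vartheta(\xi x, y) = \vartheta(x, yu) = \vartheta(x, y), \\
		\vartheta(x, \xi y) = (\xi, x)^{-b} \vartheta(x, y), \quad \vartheta(xu, y) = (y, u)^{-b} \vartheta(x, y).
	\end{gather*}
	Given $\phi_i \in V_i$, put
	\[ \phi(\iota_1(g_1) \cdots \iota_N(g_N)) := \prod_i \phi_i(g_i) \prod_{i < j} \vartheta(\det g_i, \det g_j). \]
	The identities for $\vartheta$ compensate the commutators of Lemma \ref{prop:comm}. Thus $\phi$ is left $M(F)$-invariant and right invariant under a compact open subgroup of the finite part of $\tilde{M}$, and it belongs to $\Aut^2_M$. An $i$-th slice of $\phi$ is $\phi_i$ times a locally constant function of $\det g \in \A^\times / F^\times \A^{\times r}$. Such a function is a finite linear combination of elements of $\Tw$, so the slice lies in $V_i$. After a translation, each $\phi_i$ is nonzero at a point with determinant in $U$, and then $\phi \neq 0$.

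	Part (ii) follows from Fubini's theorem, since $\phi \overline{\phi'}$ descends to $M(\A)$. For (iii), the conjugation carries $\iota_i$ to one of the possible embeddings onto the new block. The choice among these alters slices only by elements of $\Tw$.

	For (iv), let $\phi$ lie in an irreducible subrepresentation with classes $(c_1, \ldots, c_N)$. Almost all of its slices are square-integrable, hence all of them are, by continuity and finite-dimensionality. The Satake isomorphism provides a spherical Hecke operator on $\tilde{G}_{k_i, v}$ with eigenvalue $\Tr t_v^j$. On its support the valuation of the determinant is divisible by $r$. Its image under $\iota_i$ therefore commutes with $M(\mathfrak{o}_v)$, and acts on $\phi$ by the $j$-th power sum of $c_i$ for almost all $v$. So the $i$-th slices lie in $\Aut^2(c_i)$. The reverse inclusion follows from (ii). Lastly, $\phi$ is cuspidal if and only if all its slices are.
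\end{proof}

\section{Intertwining operators and Euler products}\label{sec:Euler}
Let $P \subset G_k$ be the parabolic subgroup with Levi factor $M = \prod_{i=1}^N G_{k_i}$ and unipotent radical $U_P$. For a subrepresentation $W \subset \Aut^2_M$, let $I(W)$ be the space of $\tilde{K}$-finite functions $f$ on $U_P(\A) \backslash \tilde{G}_k$ such that $\delta_P^{-1/2} f(\cdot\, \kappa)|_{\tilde{M}} \in W$ for all $\kappa \in \tilde{K}$. It carries the usual inner product.

If $g$ has Levi component $(g_1, \ldots, g_N)$ in the Iwasawa decomposition, put $H(g) := (\frac{1}{r} \log |\det g_i|)_i \in \R^N$. For $\lambda \in \CC^N$ put $f_\lambda := e^{\langle \lambda, H \rangle} f$. We have the Eisenstein series $E(f, \lambda)$ and, for each permutation $w$ of the blocks, the intertwining operator
\[ \Int(w, \lambda): I(W) \to I(wW). \]
Both are meromorphic in $\lambda$ \cite[IV.1, VI.2]{MW95}. For $N = 2$ and $w \neq 1$ we write $\Int(s)$, with $s = \lambda_1 - \lambda_2$. By Proposition \ref{prop:tensor} (iii),
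\begin{equation}\label{eqn:swap}
	\Int(s): I(V_1 \boxtimes V_2) \to I(V_2 \boxtimes V_1).
\end{equation}

We need the following consequences of the Maass--Selberg relations.

\begin{theorem}[Langlands \cite{La76}; see {\cite[IV.2.3, IV.3]{MW95}}]\label{prop:Langlands}
	Let $M = G_k \times G_{k'}$ and $f \in I(\Aut^0_M)$.
	\begin{enumerate}
		\item The poles of $\Int(s) f$ in $\Re s > 0$ are real and simple. On each region $0 < \Re s \leq C$, $|\Im s| \geq 1$, the function $\Int(s) f$ is bounded.
		\item If $k \neq k'$, there are no poles in $\Re s > 0$. If $k = k'$, the residue of $\Int(s)$ at any $s_0 > 0$ is a positive semi-definite Hermitian operator on $I(\Aut^0_M)$.
	\end{enumerate}
\end{theorem}

For cuspidal data and general $N$, the operator $\Int(w, \lambda)$ is a composite of operators exchanging two adjacent blocks, one at the argument $\lambda_i - \lambda_j$ for each pair $i < j$ inverted by $w$ \cite[IV.4.1]{MW95}. Each factor is an integral inside the general linear group formed by the two blocks, so it acts as $\Int(s)$ on the slices for that group. In particular it satisfies (i), and its poles are among those of $\Int(s)$ for the corresponding pair of classes.

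For discrete classes $c = (t_v)_v$ and $c' = (t'_v)_v$ and a large finite set $S$ of places, put
\[ L^S(s, c \times c'^\vee) := \prod_{v \notin S} \prod_{z \in t_v, \, z' \in t'_v} \left(1 - \frac{z}{z'} q_v^{-s}\right)^{-1}, \quad
\varrho^S(s, c, c') := \frac{L^S(s, c \times c'^\vee)}{L^S(s+1, c \times c'^\vee)}. \]
The product converges for $\Re s \gg 0$. By \eqref{eqn:Hermitian},
\begin{equation}\label{eqn:log}
	\log L^S(s, c \times c'^\vee) = \sum_{v \notin S} \sum_{j \geq 1} \frac{\Tr t_v^j \cdot \overline{\Tr (t'_v)^j}}{j q_v^{js}}.
\end{equation}

\begin{lemma}\label{prop:GK}
	Let $W \subset \Aut^2(c) \boxtimes \Aut^2(c')$ be a nonzero subrepresentation, and let $S$ be sufficiently large. Then $L^S(s, c \times c'^\vee)$ is meromorphic on $\CC$. If $\varrho^S(s, c, c')$ has a pole of order $n$ at $s_0$, then $\Int(s) f$ has a pole of order at least $n$ at $s_0$ for some $f \in I(W)$.
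\end{lemma}
\begin{proof}
	We may assume $W$ irreducible, so that $\Int(s)$ is a product of local operators. For $v \notin S$ we use the Gindikin--Karpelevich formula of \cite[Proposition I.2.4]{KP84} and \cite{Ga18}. It says that the local operator acts on the spherical vector by
	\[ \prod_{i, j} \frac{1 - q_v^{-1} z_{ij}}{1 - z_{ij}}, \]
	where $i$ and $j$ run over the two blocks and $z_{ij}$ is the value of the inducing character at $h_{ij}(\varpi_v^r)$. By \eqref{eqn:h}, the $z_{ij}$ are the numbers $q_v^{-s} z/z'$. Hence
	\begin{equation}\label{eqn:factorization}
		\Int(s) = \varrho^S(s, c, c') \bigotimes_{v \in S} \Int_v(s)
	\end{equation}
	on vectors that are spherical outside $S$.

	The local operators are meromorphic; see \cite[\S 2.4]{Li12} for finite places and \cite[\S 10.1]{Wa92} for smooth vectors at infinite places. They vanish at no point $s_0$. Indeed, one can choose a holomorphic section supported in the open Bruhat cell, compactly modulo $P$, for which the defining integral at the identity is a nonzero constant. By density of the $\tilde{K}_v$-finite vectors, some $\tilde{K}_v$-finite matrix coefficient of $\Int_v(s)$ does not vanish at $s_0$.

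	It follows that $\varrho^S$ is meromorphic and that the assertion on poles holds. The relation $L^S(s) = \varrho^S(s) L^S(s+1)$ then continues $L^S$.
\end{proof}

\begin{lemma}\label{prop:diverge}
	For each $v \notin S$ let $t_v$ be a multiset of $k$ complex numbers, one of which has modulus at least $1$. Then $\sum_{v, j} |\Tr t_v^j|^2 / (j q_v^{js})$ diverges at $s = 1/k$.
\end{lemma}
\begin{proof}
	By Newton's identities, the first $k$ power sums of $k$ numbers vanish only if all the numbers do. Compactness and scaling give $\delta > 0$, depending only on $k$, such that $\max_{j \leq k} |\Tr t_v^j| \geq \delta$. The series at $s = 1/k$ is thus at least $k^{-1} \delta^2 \sum_v q_v^{-1}$.
\end{proof}

\begin{definition-proposition}\label{def:sigma}
	Let $c$ be a cuspidal class of rank $k$. For all sufficiently large $S$, the abscissa of convergence of $\log L^S(s, c \times c^\vee)$ has the same value $\sigma(c) \geq 1/k$. The function $\varrho^S(s, c, c)$ has a pole at $\sigma(c)$, and it is holomorphic and nonzero for $\Re s > \sigma(c)$. If $\tau$ is a cuspidal representation of class $c$, we put $\sigma(\tau) := \sigma(c)$.
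\end{definition-proposition}
\begin{proof}
	Let $\sigma_S$ be the abscissa. It is at least $1/k$ by \eqref{eqn:Hermitian} and Lemma \ref{prop:diverge}. The series \eqref{eqn:log} has non-negative coefficients, so the Dirichlet series $L^S$ has non-negative coefficients and the same abscissa. By Landau's lemma $L^S$ is singular at $\sigma_S$. It is meromorphic by Proposition \ref{prop:tensor} (i) and Lemma \ref{prop:GK}, so $\sigma_S$ is a pole.

	For $S' \supset S$ we have $\sigma_{S'} \leq \sigma_S$, and $\sigma_{S'}$ is again a pole of $L^S$ because Euler factors have no zeros. Since $L^S$ has finitely many poles in $[1/k, \sigma_S]$, the abscissa stabilizes. The assertions on $\varrho^S$ follow.
\end{proof}

\section{The cuspidal spectrum}\label{sec:cuspidal}
\begin{lemma}\label{prop:isotropic}
	Let $V_1 \subset \Aut^0_k$ and $V_2 \subset \Aut^0_{k'}$ be stable. Assume that $k \neq k'$, or that $k = k'$ and $V_1 \perp V_2$. Then $\Int(s)$ is holomorphic on $I(V_1 \boxtimes V_2)$ for $\Re s > 0$.
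\end{lemma}
\begin{proof}
	By Theorem \ref{prop:Langlands}, we need only consider $k = k'$ and the residue $R$ at a point $s_0 > 0$. Let $f \in I(V_1 \boxtimes V_2)$. Then $Rf \in I(V_2 \boxtimes V_1)$ by \eqref{eqn:swap}, and so $\langle Rf, f \rangle = 0$ by Proposition \ref{prop:tensor} (ii). Since $R$ is semi-definite, $Rf = 0$.
\end{proof}

\begin{theorem}\label{prop:cuspidal}
	For every cuspidal class $c$, the space $\Aut^0(c)$ is minimal. Consequently, two irreducible subspaces of $\Aut^0_k$ have the same class if and only if they are twists of each other, and they are equal if they are isomorphic at almost all places.
\end{theorem}
\begin{proof}
	Suppose $\Aut^0(c) = V_1 \oplus V_2$ with $V_1$ and $V_2$ nonzero, stable and orthogonal. Then $V_1 \boxtimes V_2 \neq 0$. By Lemma \ref{prop:GK} and Definition--Proposition \ref{def:sigma}, the operator $\Int(s)$ has a pole on $I(V_1 \boxtimes V_2)$ at $\sigma(c) > 0$. This contradicts Lemma \ref{prop:isotropic}. The rest follows from Proposition \ref{prop:Clifford}.
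\end{proof}

\section{Cuspidal supports}\label{sec:support}
Let $\phi$ be an automorphic form on $\tilde{G}_k$. For every $P$, the cuspidal component of the constant term $\phi_P$ is a finite sum of terms $p(H) f_x$, where $p$ is a polynomial, $x \in \CC^N$ and $f \in I(\Aut^0(c_1) \boxtimes \cdots \boxtimes \Aut^0(c_N))$; see \cite[I.3]{MW95}.

\begin{definition}
	If the terms with given $(c_i, x_i)_i$ have nonzero sum, we call $\bw = (c_1[x_1], \ldots, c_N[x_N])$ a \emph{word} of $\phi$. Its letters are regarded as pairs $(c_i, x_i)$. If $c_i$ has rank $k_i$, then $\bw$ has rank $\sum_i k_i$, and
	\[ \mean(\bw) := \frac{\sum_i k_i \Re x_i}{\sum_i k_i}. \]
	If $\bw = \bw_1 \bw_2$ with both parts non-empty, we call $\bw_1$ a \emph{head} and $\bw_2$ a \emph{tail} of $\bw$, and also of $\phi$. A word is \emph{discrete} if, after adding a constant to all the $x_i$, it is a word of an element of $\Aut^2_k$.
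\end{definition}

Words of automorphic forms on Levi subgroups are defined in the same way. We shall use the following facts.
\begin{itemize}
	\item[(W1)] Every nonzero automorphic form has a word \cite[I.3.7]{MW95}.
	\item[(W2)] Suppose $\phi$ transforms under $A_k$ by $|\det|^{x/r}$, so that its words have mean $\Re x$. Then $|\det|^{-x/r} \phi \in \Aut^2_k$ if and only if every head of $\phi$ has mean $< \Re x$, or equivalently every tail has mean $> \Re x$. This is Langlands' criterion \cite[I.4.11]{MW95}.
	\item[(W3)] If $\phi \in \Aut^2(c)$, then $c = c_1[x_1] \boxplus \cdots \boxplus c_N[x_N]$ for each of its words. Indeed, an irreducible summand is a subquotient of the corresponding induced representation.
	\item[(W4)] If a form on the cover of $G_{k_1} \times G_{k_2}$ has the word $\bw_1 \bw_2$, with $\bw_i$ of rank $k_i$, then one of its $i$-th slices has the word $\bw_i$. Indeed, cuspidal components are detected by integration against cusp forms, and Fubini's theorem applies.
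\end{itemize}

The next two lemmas are the operations of cutting and appending mentioned in \S\ref{sec:intro}.

\begin{lemma}\label{prop:cut}
	Let $\bw_1 \bw_2$ be a word of $\phi$, with $\bw_i$ of rank $k_i > 0$. If every head of $\phi$ of rank $< k_1$ has mean $< \mean(\bw_1)$, then $\bw_1$ is discrete. If every tail of $\phi$ of rank $< k_2$ has mean $> \mean(\bw_2)$, then $\bw_2$ is discrete.
\end{lemma}
\begin{proof}
	By symmetry it suffices to treat $\bw_1$. Let $P$ have Levi factor $L = G_{k_1} \times G_{k_2}$. Write $\phi_P = \sum_j p_j(H) \psi_j$, where the $\psi_j$ are eigenfunctions of $A_L$, and the polynomials attached to each eigencharacter are linearly independent. For some $j$ and $\kappa \in \tilde{K}$, the form $\delta_P^{-1/2} \psi_j(\cdot\, \kappa)$ on $\tilde{L}$ has the word $\bw_1 \bw_2$. By (W4) it has a first slice $\phi_1$ with the word $\bw_1$. This slice is an eigenfunction of $A_{k_1}$.

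	A head of $\phi_1$ of rank $l$ gives an exponent of $A_l$ in the constant term of $\phi$ of type $(l, k_1 - l, k_2)$, hence in the constant term of type $(l, k - l)$. Apply (W1) to the corresponding component. We find that $\phi$ has a head of rank $l$ with the same mean. This mean is $< \mean(\bw_1)$, so (W2) applies to $\phi_1$.
\end{proof}

For a cuspidal class $c$, let $\Int_c(s)$ denote $\Int(s)$ on $I(\Aut^0(c) \boxtimes \Aut^0(c))$.

\begin{lemma}\label{prop:append}
	Let $V \subset \Aut^2_k$ be stable and nonzero. Suppose the words of its elements are rearrangements of $(c[x_1], \ldots, c[x_N])$, where the $x_i$ are real and $x_i < x_N$ for $i < N$. Put $z := x_N + \sigma(c)$, and suppose $\Int_c(s)$ is holomorphic at $z - x_i$ for all $i < N$.

	Then there is a nonzero automorphic form, an eigenfunction of the positive real scalars, each of whose words arises from a word of $V$ by inserting $c[z]$ somewhere after $c[x_N]$.
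\end{lemma}
\begin{proof}
	Consider $E(s) := E(f, (s, 0))$ for $f \in I(\Aut^0(c) \boxtimes V)$. The cuspidal components of $f_{(s,0)}$ have words $c[s]\, \bw$, with $\bw$ a word of $V$. The cuspidal components of $E(s)$ are obtained from these by applying the intertwining operators that move $c[s]$ past an initial part of $\bw$, possibly empty or all of $\bw$, and summing. This is the usual computation with the Bruhat decomposition; see \cite[II.1.7]{MW95}, and \cite[\S 6]{BL24} for non-cuspidal data.

	Each of these operators is a composite of factors $\Int_c(s - x_i)$, one for each letter passed. Derivatives of the factors appear if there are polynomials in $H$. Hence the terms in which $c[s]$ stays before $c[x_N]$ are holomorphic at $s = z$.

	The terms in which $c[s]$ comes last are the cuspidal components of $\Int(s) f$. The class of $V$ is $c' = c[x_1] \boxplus \cdots \boxplus c[x_N]$, and
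	\[ \varrho^S(s, c, c') = \prod_{i=1}^N \varrho^S(s - x_i, c, c). \]
	At $s = z$ the last factor has a pole, and the others are nonzero since $z - x_i > \sigma(c)$. By Lemma \ref{prop:GK} we may choose $f$ so that $\Int(s) f$ has a pole at $z$. By (W1), so does one of its cuspidal components.

	Terms with $c[s]$ in different positions cannot cancel at $s = z$, because $z$ differs from every $x_i$. Thus $E(s)$ has a pole at $z$, and its leading Laurent coefficient is the required form.
\end{proof}

\begin{proposition}\label{prop:unique-pole}
	The only pole of $\Int_c(s)$ in $\Re s > 0$ is $\sigma(c)$.
\end{proposition}
\begin{proof}
	Put $\sigma := \sigma(c)$, and suppose $\sigma' > 0$ is another pole. The poles are bounded above, by convergence of the defining integral. After adding a non-negative multiple of $\sigma$ to $\sigma'$, we may assume that $\sigma' + \sigma$ is not a pole. We still have $\sigma' \neq \sigma$.

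	The residues at $s = \sigma'$ of the series $E(f, (s/2, -s/2))$ have the single word $(c[-\sigma'/2], c[\sigma'/2])$. By (W2) they form a nonzero stable space of square-integrable forms. Lemma \ref{prop:append} now gives a form with the single word
	\[ (c[-\sigma'/2], \; c[\sigma'/2], \; c[\sigma'/2 + \sigma]). \]
	Its exponents increase, so this word is discrete by (W2).

	Let $X$ be the set of these three exponents, translated to have mean zero. Fix $v$ outside a suitable finite set, and let $B$ be the multiset of the numbers $-\log_{q_v} |z|$ for $z \in t_v$. View $X$ and $B$ as elements of the group ring $\Z[\R]$. By \eqref{eqn:Hermitian} and (W3), both $B$ and $BX$ are invariant under $x \mapsto -x$. Since $\Z[\R]$ is a domain, so is $X$. This forces $\sigma' = \sigma$, a contradiction.
\end{proof}

In particular, the holomorphy assumption in Lemma \ref{prop:append} always holds.

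\begin{theorem}\label{prop:L}
	Let $c$ and $c'$ be cuspidal classes, put $\sigma := \sigma(c)$ and $\sigma' := \sigma(c')$, and let $S$ be sufficiently large.
	\begin{enumerate}
		\item The function $\varrho^S(s, c, c')$ is holomorphic for $\Re s > 0$, except for a simple pole at $\sigma$ when $c = c'$. If $c \neq c'$, then $L^S(s, c \times c'^\vee)$ is holomorphic for $\Re s > 0$.
		\item The function $L^S(s, c \times c'^\vee)$ is holomorphic and nonzero for $\Re s \geq (\sigma + \sigma')/2$, except for a simple pole at $\sigma$ when $c = c'$.
	\end{enumerate}
\end{theorem}
\begin{proof}
	The assertion on $\varrho^S$ follows from Lemma \ref{prop:GK}, combined with Theorem \ref{prop:Langlands} (i), Lemma \ref{prop:isotropic} and Proposition \ref{prop:unique-pole}. The relation $L^S(s) = \varrho^S(s) L^S(s+1)$ completes (i).

	Put $s_0 := (\sigma + \sigma')/2$. By the Cauchy--Schwarz inequality, \eqref{eqn:log} converges absolutely for $\Re s > s_0$. In view of (i), it remains to exclude a zero at $s_0 + iy$ with $y \in \R$, where $c \neq c'$ or $y \neq 0$. Suppose there is one. We may assume $\sigma \leq \sigma'$. Put
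	\begin{multline*}
		D(s) := L^S(s + \sigma, c \times c^\vee) \, L^S(s + \sigma', c' \times c'^\vee) \\
		\cdot L^S(s + s_0 + iy, c \times c'^\vee) \, L^S(s + s_0 - iy, c' \times c^\vee).
	\end{multline*}
	The last two factors vanish at $s = 0$, and cancel the poles of the first two. By (i), the quotient $D(s)/D(s+1)$ has no pole on the real half-line $s > -\sigma$. Hence neither does $D(s)$.

	On the other hand,
	\[ \log D(s) = \sum_{v, j} \frac{|\Tr u_v^j|^2}{j q_v^{j(s + \sigma)}}, \quad u_v := q_v^{-iy} t_v \cup q_v^{(\sigma - \sigma')/2} t'_v. \]
	By Landau's lemma this series converges for all $s > -\sigma$. That contradicts Lemma \ref{prop:diverge}.
\end{proof}

\begin{theorem}\label{prop:JS}
	Let $c_i$ and $c'_j$ be cuspidal classes, and let $x_i, x'_j \in \CC$. If
	\[ c_1[x_1] \boxplus \cdots \boxplus c_N[x_N] = c'_1[x'_1] \boxplus \cdots \boxplus c'_{N'}[x'_{N'}], \]
	then $N = N'$ and the pairs $(c_i, x_i)$ are a permutation of the pairs $(c'_j, x'_j)$.
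\end{theorem}
\begin{proof}
	Otherwise, cancel the common terms and take power sums. We obtain distinct pairs $(c_i, x_i)$ and nonzero integers $n_i$ such that $\sum_i n_i a_i = 0$, where
	\[ a_i(v, j) := q_v^{-j x_i} \Tr t_v(c_i)^j \quad (v \notin S, \; j \geq 1). \]
	After adding a real constant to all $x_i$, we may assume that the minimum of the numbers $\epsilon_i := \Re x_i - \sigma(c_i)/2$ is zero. For $s > 0$, put $\langle a, a' \rangle_s := \sum_{v, j} a(v,j) \overline{a'(v,j)} / (j q_v^{js})$. Then
	\[ \langle a_i, a_l \rangle_s = \log L^S(s + x_i + \overline{x_l}, c_i \times c_l^\vee). \]
	Let $s \to 0$. By Theorem \ref{prop:L} (ii), this is $\log(1/s) + O(1)$ if $i = l$ and $\epsilon_i = 0$, and it is $O(1)$ in all other cases. Therefore
	\[ 0 = \Big\langle \sum_i n_i a_i, \sum_i n_i a_i \Big\rangle_s = \sum_{i : \, \epsilon_i = 0} n_i^2 \log(1/s) + O(1), \]
	which is absurd.
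\end{proof}

\begin{corollary}\label{prop:support}
	Let $c$ be a discrete class. All words of $\Aut^2(c)$ have the same multiset of letters, called the \emph{support} of $c$. The support is invariant under $(c_i, x_i) \mapsto (c_i, -\overline{x_i})$. If it has only one letter, then $\Aut^2(c) = \Aut^0(c)$.
\end{corollary}
\begin{proof}
	Combine Theorem \ref{prop:JS} with (W3) and \eqref{eqn:Hermitian}. In the last case, all proper constant terms vanish by (W1).
\end{proof}

\section{The residual spectrum}\label{sec:residual}
Fix a cuspidal class $c$ of rank $k_0$, and put $\sigma := \sigma(c)$. The \emph{segment} of length $N$ and center $y$ is
\[ \Sigma_N(y) := \left\{ y + \tfrac{1-N}{2} \sigma, \; y + \tfrac{3-N}{2} \sigma, \; \ldots, \; y + \tfrac{N-1}{2} \sigma \right\}. \]
A word is \emph{ascending} if it consists of the letters $c[x]$ for $x$ in a segment, in increasing order. Let $c^{(N)}$ be the $\boxplus$-sum of the classes $c[x]$ over $x \in \Sigma_N(0)$.

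Let $P \subset G_{Nk_0}$ have Levi factor $G_{k_0}^N$, and put $I_N := I(\Aut^0(c)^{\boxtimes N})$. We take $\lambda \in \CC^N$ with $\sum_i \lambda_i = 0$, and set
\[ \rho := \left( \tfrac{N-1}{2}, \ldots, \tfrac{1-N}{2} \right), \quad \lambda_0 := \sigma\rho, \quad \ell_i(\lambda) := \lambda_i - \lambda_{i+1} - \sigma, \quad \ell := \prod_{i=1}^{N-1} \ell_i. \]
Let $f \in I_N$. By Proposition \ref{prop:unique-pole}, the only singularities of $\Int(w, \lambda) f$ in the region where all $\Re \ell_i \geq 0$ are simple poles along $\ell_i = 0$, for those $i$ such that $w$ inverts $(i, i+1)$. By Theorem \ref{prop:Langlands} (i),
\begin{equation}\label{eqn:bound}
	\| \Int(w, \lambda) f \| \ll \prod_i \left(1 + |\ell_i(\lambda)|^{-1}\right) \quad \text{when} \; 0 < \Re \ell_i \leq C \; \text{for all} \; i.
\end{equation}
Thus $\ell(\lambda) \Int(w, \lambda)$ is holomorphic at $\lambda_0$, and it vanishes there unless $w$ is the longest permutation $w_0$. The singularities of a cuspidal Eisenstein series are those of its constant terms \cite[I.4.10, IV.1.9]{MW95}, so the following makes sense.

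\begin{definition}
	Let $Rf$ and $\Eis(f)$ be the values at $\lambda_0$ of $\ell(\lambda) \Int(w_0, \lambda) f$ and $\ell(\lambda) E(f, \lambda)$, respectively. The \emph{generalized Speh representation} $\Delta(c, N)$ is the image of $\Eis$.
\end{definition}

The constant term of $\Eis(f)$ along $P$ is $(Rf)_{-\lambda_0}$. Hence $\Delta(c, N)$ has only the ascending word, and by (W2) it is a stable subrepresentation of $\Aut^2(c^{(N)})$. Note that $\Delta(c, 1) = \Aut^0(c)$.

\begin{proposition}\label{prop:inner}
	For $\phi \in \Aut^2(c^{(N)})$, the part of $\phi_P$ belonging to the ascending word has the form $(\phi^\uparrow)_{-\lambda_0}$, with $\phi^\uparrow \in I_N$. There is a constant $C_N \neq 0$ such that
	\[ \langle \Eis(f), \phi \rangle = C_N \langle f, \phi^\uparrow \rangle \quad \text{for all} \; f \in I_N. \]
	In particular, $\langle f, Rf \rangle = 0$ implies $Rf = 0$.
\end{proposition}
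\begin{proof}
	We may assume $N \geq 2$. The plan is to approximate $\Eis(f)$ weakly by pseudo-Eisenstein series. For a Paley--Wiener function $\Phi(\lambda)$ with values in $I_N$, let $\theta_\Phi$ be the associated pseudo-Eisenstein series. With suitable measures, \cite[II.2.1]{MW95} gives
	\begin{equation}\label{eqn:scalar}
		\langle \theta_\Phi, \theta_{\Phi'} \rangle = \int \sum_w \left\langle \Int(w, \lambda) \Phi(\lambda), \Phi'(-w\overline{\lambda}) \right\rangle d\lambda,
	\end{equation}
	where $\Re \lambda$ is fixed and sufficiently dominant. By \eqref{eqn:bound}, we may move it to $\Re \lambda = \lambda_0 + \rho/t$ for any $t \geq 1$.

	Let $\eta$ be a smooth function with compact support in the cone $Y_1 > \cdots > Y_N$, $\sum_i Y_i = 0$. Put
	\[ h(u) := \int \eta(Y) e^{\langle u, Y \rangle} dY, \quad \Phi_t(\lambda) := h(t(\lambda - \lambda_0)) f, \quad \theta_t := \theta_{\Phi_t}. \]
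	Take $\Phi = \Phi_t$ in \eqref{eqn:scalar}, and substitute $\lambda = \lambda_0 + u/t$ with $\Re u = \rho$. The function $h$ decreases rapidly on this contour. By \eqref{eqn:bound}, the vector $t^{1-N} \Int(w, \lambda_0 + u/t) f$ is bounded uniformly in $t$ and $u$. As $t \to \infty$, it tends to $Rf / \prod_i (u_i - u_{i+1})$ if $w = w_0$, and to $0$ otherwise.

	First take $\Phi' = \Phi_t$. Since $-w\lambda_0$ is a permutation of $\lambda_0$, we have $\langle -w\lambda_0 - \lambda_0, Y \rangle \leq 0$ on the support of $\eta$. So $\Phi_t(-w\overline{\lambda})$ is uniformly bounded on the contour, and $\|\theta_t\|$ stays bounded as $t \to \infty$.

	Next fix $\Phi'$. By dominated convergence,
	\[ \lim_{t \to \infty} \langle \theta_t, \theta_{\Phi'} \rangle = \langle Rf, \Phi'(\lambda_0) \rangle \int_{\Re u = \rho} \frac{h(u) \, du}{\prod_i (u_i - u_{i+1})}. \]
	We have $\langle u, Y \rangle = \sum_i (u_i - u_{i+1}) (Y_1 + \cdots + Y_i)$, and these partial sums of $Y$ are positive. Hence the last integral is a nonzero constant times $\int \eta$. By unfolding, $\langle Rf, \Phi'(\lambda_0) \rangle = \langle \Eis(f), \theta_{\Phi'} \rangle$. Both $\theta_t$ and $\Eis(f)$ are orthogonal to the pseudo-Eisenstein series of all other cuspidal data, and pseudo-Eisenstein series are dense \cite[II.1.12]{MW95}. Therefore $\theta_t$ converges weakly to $C' (\int \eta) \Eis(f)$, for a constant $C' \neq 0$.

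	By Corollary \ref{prop:support}, $\phi_P = \sum_x p_x(H) e^{\langle x, H \rangle}$, where $x$ runs over the permutations of $\lambda_0$ and each $p_x$ is a polynomial with values in $I_N$. Unfolding gives
	\[ \langle \theta_t, \phi \rangle = \sum_x \int \eta(Y) e^{-t \langle \lambda_0 + x, Y \rangle} \langle f, p_x(-tY) \rangle \, dY. \]
	The terms with $x \neq -\lambda_0$ decay exponentially. The left side is bounded in $t$ for all $\eta$ and $f$, so $p_{-\lambda_0}$ is a constant $\phi^\uparrow$. Letting $t \to \infty$ proves the formula. For the last assertion, take $\phi = \Eis(f)$, so that $\phi^\uparrow = Rf$.
\end{proof}

\begin{remark}\label{rem:inner-Levi}
	The construction and the proof apply without change to the cover of $L = G_{Nk_0} \times G_{Nk_0}$, using the permutations that preserve both halves. We obtain a residue map $\Eis^L$ with values in $\Aut^2(c^{(N)}) \boxtimes \Aut^2(c^{(N)})$, and $\langle \Eis^L(f), \psi \rangle$ is a nonzero constant times $\langle f, \psi^\uparrow \rangle$ for all $\psi$ in that space.
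\end{remark}

\begin{lemma}\label{prop:segments}
	Let $y_1 < y_2$ be real. If the multiset $\Sigma_{N_1}(y_1) \cup \Sigma_{N_2}(y_2)$ is symmetric about its mean, then $N_1 = N_2$ or $y_2 - y_1 = (N_1 + N_2)\sigma/2$. The second condition says exactly that the union is a segment.
\end{lemma}
\begin{proof}
	Translate so that the mean is $0$; then $y_1 < 0 < y_2$. The sum of $\sinh(xu)$ over the multiset vanishes identically in $u$. This reads
	\[ \sinh(N_1 \sigma u/2) \sinh(-y_1 u) = \sinh(N_2 \sigma u/2) \sinh(y_2 u). \]
	Comparing exponentials gives $\{ N_1\sigma/2, -y_1 \} = \{ N_2\sigma/2, y_2 \}$, whence the assertion.
\end{proof}

\begin{theorem}\label{prop:MW}
	For every cuspidal class $c$ and every $N \geq 1$, we have $\Aut^2(c^{(N)}) = \Delta(c, N) \neq 0$. Moreover
	\[ \Aut^2_k = \bigoplus_{N \mid k} \; \bigoplus_{c} \Delta(c, N), \]
	where $c$ runs over the cuspidal classes of rank $k/N$.
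\end{theorem}
\begin{proof}
	The classes $c^{(N)}$ are pairwise distinct by Theorem \ref{prop:JS}. We prove the decomposition by induction on $k$. We may thus assume that all discrete words of rank $< k$ are ascending, each for some cuspidal class.

	\emph{Step 1: cutting into two segments}. Let $\phi \in \Aut^2_k$ be nonzero and belong to a single class, whose support has at least two letters. Among the words $\bw_1 \bw_2$ of $\phi$, with $\bw_i$ of rank $k_i > 0$, choose one that maximizes $\mean(\bw_1)/k_2$. By (W2) the maximum is $-\gamma$ for some $\gamma > 0$.

	Every head of rank $l$ then has mean $\leq -\gamma(k - l)$, and so every tail of rank $l$ has mean $\geq \gamma(k - l)$. Equality holds for $\bw_1$ and $\bw_2$. By Lemma \ref{prop:cut}, both are discrete. Hence $\bw_i$ is ascending for some cuspidal class $c_i$, with length $N_i$ and center $y_i$. Here $k_1 y_1 + k_2 y_2 = 0$ and $\Re y_1 < 0$.

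	Now use the symmetry in Corollary \ref{prop:support}. If $c_1 \neq c_2$ or $\Im y_1 \neq \Im y_2$, the first segment would be symmetric by itself, contrary to $\Re y_1 < 0$. So $c_1 = c_2 =: c$ and the $y_i$ are real. By Lemma \ref{prop:segments}, exactly one of the following holds.
	\begin{itemize}
		\item[(A)] The word $\bw_1 \bw_2$ is ascending.
		\item[(B)] The support is $\Sigma_n(-y) \cup \Sigma_n(y)$, with $y > 0$ and $2y \neq n\sigma$.
	\end{itemize}
	Here $\sigma = \sigma(c)$, and from now on we abbreviate the letter $c[x]$ to $x$.

	\emph{Step 2: excluding \textup{(B)}}. Fix $c$ and $n$, and let $\mathcal{Y}$ be the set of $y$ occurring in (B). We claim that
	\begin{equation}\label{eqn:descent}
		y \in \mathcal{Y} \implies y \leq n\sigma/2 \;\text{ and }\; y + \sigma/2 \in \mathcal{Y}.
	\end{equation}
	This forces $\mathcal{Y}$ to be empty.

	Let $y \in \mathcal{Y}$, and let $V$ be the space of square-integrable forms with the corresponding support. The largest letter $x^+ := y + (n-1)\sigma/2$ occurs once, and the smallest is $-x^+$. Put $z := x^+ + \sigma$, and let $\phi'$ be the form given by Lemma \ref{prop:append}. Its words have the letters
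	\[ \Sigma_n(-y) \cup \Sigma_{n+1}(y + \sigma/2), \]
	and mean $\mu := z/(2n+1) > 0$. Since $2y \neq n\sigma$, Lemma \ref{prop:segments} shows that this multiset is not symmetric. By Corollary \ref{prop:support} and (W2), $\phi'$ has a head of mean $\geq \mu$.

	Among the heads of $\phi'$ of maximal mean, choose one of minimal rank, say $\bu$. It is discrete by Lemma \ref{prop:cut}. It contains $z$, because initial parts of words of $V$ have mean $\leq 0$. Hence it also contains $x^+$. Deleting $z$ from $\bu$ leaves between $1$ and $2n - 1$ letters, which form a head $\bu'$ of a word of $V$. Thus $\mean(\bu') < 0$.

	Suppose the letters of $\bu$ form a segment. Then those of $\bu'$ form a segment with top $x^+$ and bottom $\geq -x^+$, so $\mean(\bu') \geq 0$, which is impossible. By the induction hypothesis and Step 1, $\bu$ therefore has $2n$ letters, and they form a translate of a support of type (B).

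	The word of $\phi'$ that begins with $\bu$ thus ends with a single further letter $x$. We have $x \leq \mu$ because $\mean(\bu) \geq \mu$. We have $x > 0$ because $x$ is a tail of a word of $V$. So the extreme letters of $\bu$ are $-x^+$ and $z$, and its center of symmetry is $\sigma/2$. After translation by $-\sigma/2$, its largest letter is $x^+ + \sigma/2$. This means that $y + \sigma/2 \in \mathcal{Y}$.

	Moreover, the letters of $\bu$ have sum $z - x = n\sigma$. The inequality $x \leq \mu$ becomes $z \leq (2n+1)\sigma/2$, that is, $y \leq n\sigma/2$. This proves \eqref{eqn:descent}.

	\emph{Step 3: conclusion}. We have shown that every discrete class of rank $k$ is some $c^{(N)}$, and that every nonzero $\phi \in \Aut^2(c^{(N)})$ has the ascending word. If $\phi$ is orthogonal to $\Delta(c, N)$, then $\phi^\uparrow = 0$ by Proposition \ref{prop:inner}, and so $\phi = 0$. Hence $\Aut^2(c^{(N)}) = \Delta(c, N)$, which completes the induction.

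	Finally, suppose $\Delta(c, N) \neq 0$. Lemma \ref{prop:append} gives a nonzero form whose only word is ascending of length $N + 1$. This word is discrete by (W2), so $\Delta(c, N+1) = \Aut^2(c^{(N+1)}) \neq 0$.
\end{proof}

It remains to repeat the argument of \S\ref{sec:cuspidal} for residual forms.

\begin{theorem}\label{prop:Speh-minimal}
	Each $\Delta(c, N)$ is minimal. In particular, it is irreducible for Savin covers.
\end{theorem}
\begin{proof}
	Write $\Delta := \Delta(c, N)$, and suppose $\Delta = V_1 \oplus V_2$ with $V_1$ and $V_2$ nonzero, stable and orthogonal. Consider $L = G_{Nk_0} \times G_{Nk_0}$ inside $G_{2Nk_0}$. By (W1) and (W4), the map $\psi \mapsto \psi^\uparrow$ is injective on $\Delta \boxtimes \Delta$. Hence the map $\Eis^L$ of Remark \ref{rem:inner-Levi} is onto $\Delta \boxtimes \Delta$. Inducing to $\tilde{G}_{2Nk_0}$, we obtain a surjection and an injection
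	\[ \Eis^L: I_{2N} \to I(\Delta \boxtimes \Delta), \qquad (\cdot)^\uparrow: I(\Delta \boxtimes \Delta) \to I_{2N}, \]
	which are adjoint up to a nonzero constant.

	Let $\psi = \Eis^L(f)$. The longest permutation of $2N$ blocks is the longest one within $L$, followed by the exchange of the two halves. Factor $\Int(w_0, \lambda)$ accordingly, and take first the residues along $\ell_i = 0$ for $i \neq N$. Since intertwining operators commute with constant terms inside $L$, the result is $(\Int(s) \psi)^\uparrow$, where $\ell_N = s - N\sigma$. So $\Int(s)\psi$ has at most a simple pole at $N\sigma$, and
	\[ Rf = \Big( \Res_{s = N\sigma} \Int(s) \psi \Big)^\uparrow. \]
	Consequently $\langle f, Rf \rangle$ is a constant multiple of $\langle \psi, \Res_{s = N\sigma} \Int(s)\psi \rangle$.

	Take $\psi \in I(V_1 \boxtimes V_2)$. The last inner product vanishes by \eqref{eqn:swap} and Proposition \ref{prop:tensor} (ii). Proposition \ref{prop:inner}, applied with $2N$ blocks, gives $Rf = 0$. Thus $\Int(s)$ is holomorphic at $N\sigma$ on $I(V_1 \boxtimes V_2)$. However,
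	\[ \varrho^S(s, c^{(N)}, c^{(N)}) = \prod_{x, x' \in \Sigma_N(0)} \varrho^S(s + x - x', c, c) \]
	has a pole at $s = N\sigma$, since one argument equals $\sigma$ there and all the others are larger. This contradicts Lemma \ref{prop:GK}.
\end{proof}

\begin{corollary}\label{prop:mult-one}
	If $\pi$ and $\pi'$ are irreducible subspaces of $\Aut^2_k$ with $\pi_v \simeq \pi'_v$ for almost all $v$, then $\pi = \pi'$. In particular, the genuine discrete spectrum of $\tilde{G}_k$ is multiplicity-free.
\end{corollary}
\begin{proof}
	They have the same class, so they lie in the same $\Delta(c, N)$ by Theorem \ref{prop:MW}. Now apply Theorem \ref{prop:Speh-minimal} and Proposition \ref{prop:Clifford}.
\end{proof}

\begin{remark}\label{rem:sigma}
	For $m = 1$ we have $\sigma(\tau) = 1$ by \cite{JS81}. Other values occur for covers. The cuspidal theta representations of the double cover of $\GL_2$ \cite{GP80} have
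	\[ L^S(s, \tau \times \tau^\vee) = \zeta_F^S(s-1) \, \zeta_F^S(s)^2 \, \zeta_F^S(s+1), \]
	so $\sigma(\tau) = 2$ for them. The conjectural global Shimura correspondence predicts that $\sigma(\tau)$ is always a positive integer, equal to $1$ when $\tau$ lifts to a cuspidal representation. We have not proved this, and none of the results above depends on it. The conjectures used in \cite{Ka19} do specify the point $s = 1$, so they are not fully settled here.
\end{remark}

\section{Classical groups and their covers}\label{sec:classical}
Let $G$ be a symplectic group over $F$, or the special orthogonal group of a quadratic space whose dimension is odd or at least $6$. Let $\tilde{G}$ be any ad\`elic BD-cover of $G$, and let $M = \prod_{i=1}^n \GL_{d_i} \times G^\flat$ be a Levi subgroup. Write $\Aut^2(\tilde{M})$ and $\Aut^2(\tilde{G}^\flat)$ for the genuine discrete spectra.

\begin{corollary}
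	We have
	\[ \Aut^2(\tilde{M}) = \bigoplus \Delta(c_1, N_1) \otimes \cdots \otimes \Delta(c_n, N_n) \otimes \Aut^2(\tilde{G}^\flat), \]
	where $N_i \mid d_i$ and $c_i$ runs over the cuspidal classes of rank $d_i/N_i$. For each $i$, the representations $\Delta(c_i, N_i)$ are irreducible and pairwise non-isomorphic. Hence, if $\pi_1 \otimes \cdots \otimes \pi_n \otimes \pi^\flat$ occurs in $\Aut^2(\tilde{M})$, its multiplicity equals that of $\pi^\flat$ in $\Aut^2(\tilde{G}^\flat)$.
\end{corollary}
\begin{proof}
	By \cite[Theorem 4.2]{Li25}, the restriction of a central $\mathbf{K}_2$-extension of $G$ to any Levi subgroup is the external Baer sum of its restrictions to the factors. Applied to $M$, this shows that $\Aut^2(\tilde{M})$ is the tensor product of the discrete spectra of the factors. Applied to the Levi subgroup obtained by replacing each $\GL_{d_i}$ by its diagonal torus, it shows that the cover of $\GL_{d_i}$ has $\beta = 0$. So \eqref{eqn:hyp} holds, and Theorems \ref{prop:MW} and \ref{prop:Speh-minimal} apply.
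\end{proof}

\end{document}
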